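\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Dense non-intersecting paths in a Brownian environment]
{Dense non-intersecting paths in a Brownian environment: the super-rough upper bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the optimal configuration of order $n$ non-intersecting paths in Brownian last-passage percolation on an $n\times n$ torus. This is a limit of rhombus tilings with independent random weights at zero temperature. Such systems are predicted to be super-rough: the height function should have variance of order $(\log n)^2$ and maximum of order $(\log n)^{3/2}$. We prove upper bounds of exactly these orders at every non-degenerate slope. The bound on the maximum also holds in arbitrary domains with planar boundary values. The proof rests on an exact description of the model. The cells of its phase diagram have independent exponential areas, and given the diagram each height is a difference of two linear statistics of random spanning trees.
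\end{abstract}

\maketitle

\section{Introduction}

Non-intersecting paths lead to the Gaussian Unitary Ensemble (GUE) in two ways. In the first, the paths are chosen at random and there is no environment. A uniform domino tiling of the Aztec diamond of size $n$ is of this kind. Johansson \cite{Jo} showed that the positions of its paths on a line form a discrete analogue of GUE. He deduced that the height function $h$, which counts the paths, satisfies
\begin{equation}\label{1.1}
\operatorname{var}\,(h(f)-h(f'))\asymp\log n
\end{equation}
for distant points on such a line in the temperate zone. This is the counterpart of the number variance of GUE.

In the second, the environment is random and the paths are optimal. Let $W_1,\dots,W_n$ be independent Brownian motions, and give a monotone path $\pi$ with values in $\{1,\dots,n\}$ the weight $\int dW_{\pi(t)}(t)$. The largest total weight of $k$ non-intersecting paths is distributed as the sum of the $k$ largest eigenvalues of a GUE matrix, \cite{Ba}, \cite{OY}. This identity does not say where the optimal paths are. In an $n\times n$ square a single path wanders a distance of order $n^{2/3}$, and $k$ paths occupy a region of width $k^{1/3}n^{2/3}$; see \cite{BGHH} for the lattice models. When $k$ is proportional to $n$ the paths fill the square. They again form a tiling, now with random weights, and we can ask what replaces \eqref{1.1}.

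This question has a long history in physics, where the paths are domain walls or flux lines in a medium with impurities, \cite{Ka}, \cite{Fi}. The renormalization group calculations of Cardy and Ostlund \cite{CO} and of Toner and DiVincenzo \cite{TD} predict a {\it super-rough} phase, with
\begin{equation}\label{1.2}
\operatorname{var}\,(h(f)-h(f'))\asymp(\log n)^2 .
\end{equation}
Simulations of ground states agree, \cite{ZMS}. The corresponding prediction for the extremes is, \cite{ZLF},
\begin{equation}\label{1.3}
\max|h-\E h|\asymp(\log n)^{3/2}.
\end{equation}

We prove the upper bounds in \eqref{1.2} and \eqref{1.3} for optimal paths in a Brownian environment on a torus (Theorem \ref{main}). We also prove the upper bound in \eqref{1.3} in any domain with planar boundary values (Theorem \ref{dirichlet}). We do not prove the matching lower bounds, and we do not treat positive temperature.

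The method is to consider all slopes at once. In section 2 we introduce the phase diagram, a subdivision of a half-plane with one cell for each homology class of paths. We state three results about it and derive the theorems from them. Section 3 uses rhombus tilings with exponential weights to prove the first two: the cells have independent exponential areas, and the heights are controlled by a random spanning tree of the diagram. Section 4 proves the third, an estimate for the electrical network defined by the diagram. The square in \eqref{1.2} appears there as a product of two resistances of order $\log n$, one in this network and one in its planar dual.

The first rigorous results on dimers in this class are due to Duits and Van Peski \cite{DV}. They treat the free energy and the turning points of an Aztec diamond with Gamma weights, and they survey the physics literature. For related continuous surfaces in a periodic random environment, Dembin, Elboim, Hadas and Peled \cite{DEHP} bound the height by a power of $n$. Our input from dimer theory is the spectral transform of Kenyon and Okounkov \cite{KO}, the integrable system of Goncharov and Kenyon \cite{GK}, and the formulas of Fock \cite{Fo} and of Boutillier, Cimasoni and de Tili\`ere \cite{BCT}. Zero temperature limits of this theory, for deterministic weights, appear in \cite{BB} and \cite{Ge}. The spanning trees come from \cite{ABKS} and \cite{JS}. The independence of the areas resembles that of the soliton components in the box-ball system, \cite{FG}.

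\section{Non-intersecting paths on a torus}

\subsection{Basic definitions}

A {\it height function} is a map $h:\R\times\Z\to\Z$ which is right-continuous and non-decreasing in $t$ and satisfies $h(t,i)-h(t,i-1)\in\{0,1\}$. Its level lines $t\mapsto\min\{i:h(t,i)\ge r\}$, $r\in\Z$, are non-intersecting monotone paths. Let $W_1,\dots,W_n$ be independent standard Brownian motions, and define the {\it energy}
\[
H(h)=\sum_{i=1}^n\int_0^n\bigl(h(t,i)-h(t,i-1)\bigr)\,dW_i(t).
\]
Minimizing $H$ is last-passage percolation in the environment $-W$. We say that $h$ has {\it class} $x=(k,j)$ if
\[
h(t,i+n)=h(t,i)+k,\qquad h(t+n,i)=h(t,i)+j .
\]
On the torus there are then $k$ particles, which make $nj$ jumps in all. Let $\sigma(x)$ be the minimal energy in the class $x$, and put
\[
V=\{(k,j)\in\Z^2:0<k<n,\ j\ge1\},\qquad\partial=\{(k,0):0\le k\le n\}.
\]
For $x\in V\cup\partial$ there is almost surely a unique minimizer $h_x$ with $h_x(0,0)=0$; see section 3.2. Its deviation from a plane is
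\[
v_x(t,i)=h_x(t,i)-(jt+ki)/n .
\]

\begin{theorem}\label{main}
For each $\delta>0$ there is a constant $C$ such that the following holds. If $n\ge2$, $\delta n\le k\le(1-\delta)n$, $\delta n\le j\le n/\delta$ and $x=(k,j)$, then
\[
\sup_{t,i}\E\,[v_x(t,i)^2]\le C(\log n)^2,\qquad
\E\Bigl[\sup_{t,i}|v_x(t,i)|\Bigr]\le C(\log n)^{3/2}.
\]
\end{theorem}

By a {\it domain} we mean a finite union of sets $[s,t)\times\{i\}$ contained in $[1,n/2]^2$.

\begin{theorem}\label{dirichlet}
Let $h_0(t,i)=\lfloor\theta_1t+\theta_2i\rfloor$, where $\delta\le\theta_1\le1/\delta$ and $\delta\le\theta_2\le1-\delta$. There is a constant $C=C(\delta)$ such that the following holds with probability at least $1-Cn^{-5}$. For every domain $D$, every $h$ which minimizes $H$ among the height functions equal to $h_0$ outside $D$ satisfies
\[
\sup|h-h_0|\le C(\log n)^{3/2}.
\]
\end{theorem}

We write $L=\log n$ and assume, as we may, that $n$ is large. The constants $c$, $C$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $\delta$, except in section 3. {\it With high probability} means with probability $1-O(n^{-10})$.

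Subtracting $n^{-1}\sum_iW_i$ from each $W_i$ adds a multiple of $k$ to $\sigma$ and leaves the minimizers on the torus unchanged. We therefore assume that $\sum_iW_i=0$. The map $h(t,i)\mapsto i+h(t,-i)$, which exchanges particles and holes, then gives a symmetry $k\leftrightarrow n-k$. Put $b_i=W_i(n)$. In the class $(k,0)$ the particles rest on the $k$ levels with the smallest $b_i$.

We need some rough information on $\sigma$ and on
\[
g_k(\epsilon)=\max_{j\ge0}\,(-\epsilon j-\sigma(k,j)).
\]

\begin{lemma}\label{rough}
{\rm(i)} There are numbers $\gamma_k\in(0,\infty)$, $0<k<n$, with $\gamma_1=n-1$, such that the following holds. If $0<\epsilon\le1/4$, $M\ge1$ and $0\le t\le n$, then with probability at least $1-Ce^{-cM^2}$,
\[
|g_k(\epsilon)-\gamma_kn/\epsilon|\lesssim nM,\qquad
|h(t,0)-\gamma_kt/\epsilon^2|\lesssim n(\gamma_k+M)\epsilon^{-3/2}.
\]
Here $h$ is any minimizer, with $h(0,0)=0$, in a class that attains $g_k(\epsilon)$.

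{\rm(ii)} With high probability, for all $(k,j)$,
\begin{equation}\label{crude}
0\le-\sigma(k,j)\lesssim n\sqrt{\min(k,n-k)(j+1)}.
\end{equation}
Almost surely the same holds with a random constant.
\end{lemma}

\begin{proof}
(i) Consider $k$ particles on the circle of $n$ levels during $[s,t]$, with free endpoints. Let $N$ be the number of jumps divided by $n$, and let $g(\epsilon;s,t)$ be the maximum of $-H-\epsilon N$. Any configuration can be changed instantly into any other while increasing $N$ by at most $n$. Hence $g$ is additive in the time interval up to $O(\epsilon n)$, and $g_k(\epsilon)=g(\epsilon;0,n)+O(\epsilon n)$. By Brownian scaling,
\[
\E\,g(\epsilon;0,t)=\gamma_kt/\epsilon+O(\epsilon n)
\]
for some $\gamma_k\le k\gamma_1$. Comparing two constant configurations shows that the left side is unbounded in $t$, so $\gamma_k>0$. Gaussian concentration now gives $g(\epsilon;0,t)=\gamma_kt/\epsilon+O(nM)$ with the stated probability.

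The restriction of $h$ to $[0,t]$ is optimal up to $O(\epsilon n)$. Its $N$ therefore satisfies
\[
g(\epsilon';0,t)\ge g(\epsilon;0,t)-(\epsilon'-\epsilon)N-O(\epsilon n).
\]
Take $\epsilon'=\epsilon(1\pm\sqrt\epsilon)$ and use $|h(t,0)-N|\le n$ to get the second estimate.

For $k=1$ and $\epsilon=1$, let $Y_i(t)$ be the best value of a path ending at level $i$. This is a Brownian motion pushed upwards by $Y_{i+1}-1/n$. The gaps $Y_i-Y_{i+1}+1/n$, $i\in\Z/n\Z$, form a driftless reflected Brownian motion in the unit simplex which satisfies the skew symmetry condition. Its stationary law is uniform, \cite{Wi}. A gap has quadratic variation $2\,dt$, so the mean rate of pushing equals the density of a gap at $0$. This is $n-1$.

(ii) Assume $1\le k\le n/2$. Simultaneous jumps at all levels do not change the energy, so $\sigma(k,j)\le\sigma(k,0)\le0$. Let $Y^i$ be the best value of $-H-\epsilon N$ on $[0,n]$ for one path starting at level $i$. By superadditivity $\E Y^i\le n\gamma_1/\epsilon$, and $\operatorname{var}Y^i\le n$. Thus
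\[
\E[-\sigma(k,j)]\le\epsilon j+\E\max_{|I|=k}\sum_{i\in I}Y^i\le\epsilon j+kn^2/\epsilon+n\sqrt k .
\]
Take $\epsilon=n\sqrt{k/(j+1)}$. A deviation of size $n\sqrt{k(j+1)}$ has probability at most $e^{-n(j+1)/2}$, and we sum over $(k,j)$.
\end{proof}

\subsection{The phase diagram}

For $B=(\lambda,\nu)$ with $\nu<0$, let
\[
F(B)=\max_{x\in V\cup\partial}\,(B\cdot x-\sigma(x)).
\]
The {\it cell} $C_x$ is the set where $x$ attains the maximum. The cells form a locally finite subdivision of the half-plane, the {\it phase diagram}. For $x\in V$ the cell is a bounded convex polygon, and we denote its area by $a_x$.

\begin{theorem}\label{areas}
The areas $a_x$, $x\in V$, are independent, and $a_{(k,j)}$ is exponential with mean $n/j$. Moreover $\gamma_k=k(n-k)$.
\end{theorem}

If $C_x$ and $C_y$ share a bounded side $e^*$, we join $x$ and $y$ by a straight edge $e$. It is perpendicular to $e^*$, and we give it the conductance $c_e=|e^*|/|e|$. Write $\nabla_eu=u(y)-u(x)$ and
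\[
\cE(u,u')=\sum_ec_e\nabla_eu\,\nabla_eu',\qquad\cE(u)=\cE(u,u),\qquad
\Delta u(x)=\sum_yc_{xy}(u(x)-u(y)).
\]
The coordinates $k$ and $j$ are harmonic on $V$, because the sides of a polygon sum to zero. For finitely supported $\eta$ we have the identity
\begin{equation}\label{cacc}
\cE(\eta u)=\sum_{e=xy}c_eu(x)u(y)(\nabla_e\eta)^2+\sum_x\eta(x)^2u(x)\Delta u(x).
\end{equation}

Extend $\sigma$ to the strip $[0,n]\times[0,\infty)$ as the Legendre transform of $F$. The extension is convex, piecewise linear in the interior, and still satisfies \eqref{crude}. Its gradient jumps by $c_e|e|$ across $e$. If $\partial_e$ denotes the derivative along $e$, this means that
\begin{equation}\label{hess}
\sum_ec_e|e|\int_ew\,(\partial_e\psi)^2=\int w\,D^2\sigma(\nabla^\perp\psi,\nabla^\perp\psi)
\end{equation}
for smooth $\psi$ and any weight $w\ge0$. For $w=1$ the left side is at least $\cE(\psi)$. Suppose that $\psi$ is supported in a rectangle with sides of order $\kappa$ and $J$, that $|\partial_k\psi|\lesssim M/\kappa$ and $|\partial_j\psi|\lesssim M/J$, and that $|\sigma|\le\Sigma$ on a proportionally larger rectangle. Integrating $\partial_k^2\sigma$ and $\partial_j^2\sigma$ by parts against a cutoff, we get
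\begin{equation}\label{cutoff}
\cE(\psi)\lesssim M^2\Sigma/(\kappa J).
\end{equation}

The sides $e^*$ form the dual network $\Gamma$, in which $e^*$ has {\it resistance} $c_e$. Fix the cell $C_o$ with $o=(\lfloor n/2\rfloor,n^{45})$. Let $R_e$ be the largest effective resistance in $\Gamma$ between an endpoint of $e^*$ and a vertex of $C_o$, defined using finitely supported flows. For a function $G$ with finite support in $V$, put
\[
\cS(G)=\sum_ec_e(\nabla_eG)^2(c_e+R_e).
\]
For $f=(t,i)$ we regard $h(f)=(h_x(f))_x$ and $v(f)=(v_x(f))_x$ as functions on $V\cup\partial$.

\begin{proposition}\label{tree}
Suppose that $G$ is determined by $\sigma$ and that $|c_e\nabla_eG|\le1$ for all $e$. Then, for each $f$ and $|s|\le1$,
\[
\E\bigl[\exp\bigl(s\,\cE(G,h(f))\bigr)\bigm|\sigma\bigr]\le\exp(Cs^2\cS(G)).
\]
\end{proposition}

Let $U$ be the set of $x\in V$ with $C_x\subset\{\nu<-n^{-20}\}$. By \eqref{crude}, $U$ and its neighbours lie in $j\lesssim n^{43}$. For $x_0$ as in Theorem \ref{main}, the {\it Green function} $G$ is defined by $\Delta G=\delta_{x_0}$ on $U$ and $G=0$ elsewhere. It drives a unit current, so $|c_e\nabla_eG|\le1$.

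\begin{proposition}\label{green}
With high probability, every such $x_0$ lies in $U$ and satisfies
\[
\cS(G)\lesssim L^2(1+a_{x_0}^{-1/2}),
\]
and $G(k,j)\lesssim j/n$ at all neighbours of $\partial$.
\end{proposition}

Theorem \ref{areas} and Proposition \ref{tree} are proved in section 3, and Proposition \ref{green} in section 4. We first show how they give the main results.

\subsection{Fluctuations of the height function}

\begin{proof}[Proof of Theorem \ref{main}]
By periodicity and monotonicity it is enough to consider integer points $f\in[0,n]^2$. For $y\notin U$ let $\pi(y)=\sum_xc_{xy}G(x)\ge0$. Since $k$ and $j$ are harmonic, $\sum_y\pi(y)j_y=j_{x_0}$ and
\begin{equation}\label{repr}
X:=\cE(G,h(f))=\cE(G,v(f))=v_{x_0}(f)-\sum_{y\notin U}\pi(y)v_y(f).
\end{equation}
We claim that, with high probability, the last sum is $O(L)$ for all $f$.

If $y\in V$ and $\pi(y)>0$, then $C_y$ meets the line $\nu=-\epsilon$, where $\epsilon=n^{-20}$. So $y$ attains $g_k(\epsilon)$ for its $k$. Lemma \ref{rough}(i), with $M=L$ and $1\le\gamma_k\le n^2$, gives $j_y\gtrsim n\epsilon^{-2}$ and $|v_y(f)|\lesssim n^3\epsilon^{-3/2}\lesssim n^{-8}j_y$. These $y$ contribute $O(1)$.

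Next let $y=(k,0)$. We have $v_y=0$ if $k=0$ or $k=n$. In general $|v_y(f)|\lesssim\sqrt{nL}$ by Hoeffding's inequality, since the order of the $b_i$ is uniform. The width of $C_y$ in the $\lambda$ direction is $\sum_xc_{xy}j_x$, and for $0<k<n$ it is the gap between two consecutive values of the $b_i$. By Proposition \ref{green},
\[
\sum_{0<k<n}\pi(k,0)\lesssim n^{-1}\max_i|b_i|\lesssim\sqrt{L/n}.
\]
This proves the claim.

By Proposition \ref{tree},
\begin{equation}\label{tail}
\PP[|X|>r\mid\sigma]\le2\exp\bigl(-c\min(r^2/\cS(G),r)\bigr).
\end{equation}
Thus $\E[X^2\mid\sigma]\lesssim1+\cS(G)$ and $\E[\max_f|X|\mid\sigma]\lesssim\sqrt{L\cS(G)}+L$. Now apply Proposition \ref{green}, and note that $\E a_{x_0}^{-1/2}\lesssim1$ by Theorem \ref{areas}. On the exceptional events we use $|v_{x_0}|\lesssim n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dirichlet}]
By Theorem \ref{areas}, with high probability there is an $x$ with $a_x\ge1$ within distance $C\sqrt L$ of $(\theta_2n,\theta_1n)$. By \eqref{repr} and \eqref{tail}, with high probability $|h_x-h_0|\le K$ on $[0,n]^2$ for an integer $K\lesssim L^{3/2}$.

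Put $h^+=h_x+K$. On $[0,n]^2\setminus D$ we have $\max(h,h^+)=h^+$ and $\min(h,h^+)=h_0$. So the maximum is a competitor for $h^+$ on the torus, and the minimum is a competitor for $h$. Since $H$ is linear, their energies add up to $H(h^+)+H(h)$, and both must be minimizers. Uniqueness on the torus gives $h\le h^+$. The lower bound is proved in the same way.
\end{proof}

\section{Rhombus tilings with exponential weights}

In this section $n$ is fixed and constants may depend on it, except in section 3.2, where they are absolute.

\subsection{Action-angle variables}

Let $m$ be prime to $n$. A rhombus tiling of the $m\times n$ torus is given by a function $h:\Z^2\to\Z$ whose increments along $(1,0)$, $(0,1)$ and $(1,1)$ lie in $\{0,1\}$, and which satisfies $h(r,i+n)=h(r,i)+k$ and $h(r+m,i)=h(r,i)+j$. The classes $(k,j)$ fill the triangle with corners $(0,0)$, $(n,0)$, $(0,m)$. Let $V_m$ be the set of its interior lattice points. Given a real $m\times n$ matrix $\omega$, the energy is
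\[
\sum_{r,i}\omega(r,i)\bigl(h(r,i)-h(r,i-1)\bigr).
\]
We define $\sigma$, $h_x$, the cells (which now fill the plane) and the networks as before. A tiling with $k=1$ is an arbitrary choice of one $i$ for each $r$, so
\begin{equation}\label{onebead}
\min_j\sigma(1,j)=\sum_r\min_i\omega(r,i).
\end{equation}

Let $\mathcal M_b$ be the affine space of matrices with $\sum_i\omega(r,i)=0$ and $\sum_r\omega(r,i)=b_i$, where the $b_i$ are generic with sum zero. The boundary values of $\sigma$ are constant on $\mathcal M_b$. For fixed boundary values, Alexandrov's theorem says that $\sigma\mapsto a$ is a bijection from the set where all cells have positive area onto $(0,\infty)^{V_m}$. It is $C^1$, with Jacobian $-\Delta$; see \cite{GLSY}.

For $t\in\R^{V_m}$, let $[t]$ be the nearest point of $\Z^{V_m}$ in the norm $\cE^{1/2}$, with zero boundary values. Let $d(f)$ be the harmonic function on $V_m$ with boundary values $h_y(f)$.

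\begin{proposition}\label{aa}
Up to a constant factor, the image of Lebesgue measure on $\mathcal M_b$ under $\omega\mapsto(a,(h(f))_f)$ is obtained from the measure $da\,dt$ on $(0,\infty)^{V_m}\times[0,1]^{V_m}$ by setting
\[
h(f)=[t+d(f)]-[t].
\]
\end{proposition}

\begin{proof}
Add $\sum_{r,i}\epsilon_r(h(r+1,i)-h(r,i))$ to the energy, with small generic $\epsilon_r$. Give a rhombus of energy $E$ the weight $e^{-\beta E}$. Then $\mathcal M_b$ parametrizes the gauge classes of weights on the hexagonal lattice with prescribed, generic weights of the zig-zag paths.

We recall the spectral theory, \cite{KOS}. Let $P=\sum p_xz^kw^j$ be the characteristic polynomial, so that $|p_x|$ is the partition function of the class $x=(k,j)$. For almost all $\omega$, the curve $P=0$ is a smooth Harnack curve. The complement of its amoeba has one component for each class $x$. It is bounded by the image of a real oval $A_x$ if $x\in V_m$, and of an arc $A_x$ of the outer oval otherwise. For $x\in V_m$ let $a^\beta_x$ be the area of the component. The Ronkin function equals $B\cdot x-\sigma^\beta_x$ there, and the derivatives of $\sigma^\beta_x/\beta$ in the energies are the rhombus probabilities in the Gibbs measure of slope $x$. Let $\bar h_x$ be the mean height function in this measure.

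Let $\zeta_x$ be the holomorphic differentials normalized on the ovals, $\Omega$ the period matrix, and $\theta$ the Riemann theta function. Put $Q=2\pi(\operatorname{Im}\Omega)^{-1}$. The discrete Abel map is $d^\beta_x(f)=\sum_yh_y(f)\int_{A_y}\zeta_x$, where $y$ runs over the boundary classes and the arcs are oriented so that the integrals sum to $1$. Finally, let $(\Xi\tau)(f)$ be the alternating sum of $\tau$ over the six neighbours of $f$. We use the following known facts.

\begin{itemize}
\item[(A)] (\cite[sections 2.2 and 4]{KO}, \cite[section 4]{Ol}.) The smooth Harnack curves with given points at infinity are parametrized by $a^\beta\in(0,\infty)^{V_m}$. For $y=(k,j)\in V_m$, the two periods of $\eta_y=p_yz^kw^j\,dz/(zw\,\partial_wP)$ associated with $x$ are, up to sign, the derivatives of $a^\beta_x$ and of $2\pi\sqrt{-1}\,\sigma^\beta_x$ in $\log|p_y|$. Hence $\partial a^\beta/\partial\sigma^\beta=-Q$.
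\item[(B)] (\cite{KO}, \cite{GK}, \cite{Fo}, \cite{BCT}; see also \cite[Theorem 2.8]{Ge}.) The gauge classes with a given curve and given zig-zag weights are in bijection with $t\in(\R/\Z)^{V_m}$. The logarithms of the face weights are $\pm\Xi\log\theta(t+d^\beta(\cdot))$ plus terms independent of $t$.
\item[(C)] (Edge probabilities in the gaseous phases, \cite{BCT}.) Up to a constant, $\bar h(f)=d^\beta(f)+Q^{-1}\nabla\log\theta(t+d^\beta(f))$.
\end{itemize}

The operator $\Xi$ is antisymmetric on periodic functions. By Fourier analysis, its range is the space of variations of the logarithmic face weights along $\mathcal M_b$. Hence $(\Xi\tau,\Xi\tau')\mapsto\langle\Xi\tau,\tau'\rangle$ is a constant symplectic form on $\mathcal M_b$; it is the form of \cite{GK}. A variation $\Xi\tau$ changes $\sigma^\beta_x$ by $\pm\langle\Xi\tau,\bar h_x-d^\beta_x\rangle$. So the Hamiltonian vector field of $\sigma^\beta_x$ is $\pm\Xi(\bar h_x-d^\beta_x)$. By (B) and (C), it moves $t$ with velocity $\pm Q^{-1}\delta_x$. By (A), the vector field of $a^\beta_x$ is then $\pm\partial/\partial t_x$. Consequently Lebesgue measure on $\mathcal M_b$ is a multiple of $da^\beta dt$.

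By Poisson summation, $z+Q^{-1}\nabla\log\theta(z)$ is the mean $[z]_\beta$ of the law on $\Z^{V_m}$ with weights $\exp(-\frac12\langle u-z,Q(u-z)\rangle)$. So (C) reads
\begin{equation}\label{warm}
\bar h(f)-\bar h(0)=[t+d^\beta(f)]_\beta-[t]_\beta .
\end{equation}

Now let $\beta\to\infty$. Since $\log|p_x|=-\beta\sigma(x)+O(1)$, we have $a^\beta/\beta^2\to a$ locally uniformly in $\omega$. These maps are uniformly proper: by \eqref{onebead}, for large $\omega$ some bounded cell contains a disc of radius comparable to $|\omega|$. Hence the image of Lebesgue measure under $a$ is a multiple of $da$. In particular, almost everywhere all cells have positive area. At such points $\sigma^\beta_x/\beta\to\sigma(x)$, and concavity in the energies gives $\bar h_x-\bar h_x(0)\to h_x$ almost everywhere.

For almost every $a$ the edges form a triangulation by triangles of area $1/2$. For $x\ne y$ the integral of $\eta_y$ over $A_x$ is, up to sign,
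\[
\int|p_y|e^{B\cdot y}\,|\nabla_BP|^{-1}|dB|,
\]
taken along the boundary of the component $x$. Along the side dual to $xy$ two monomials dominate, and the integrand tends to $1/|x-y|$. Near a vertex three affinely independent monomials dominate, and it is bounded. Elsewhere it decays exponentially. So the integral is $\beta c_{xy}+o(\beta)$. The integral over $A_y$ is then determined, because the real ovals bound half of the curve. Also $\partial\sigma^\beta_x/\partial\log|p_y|\to-\delta_{xy}$, since one monomial dominates inside each component. By (A), $Q/\beta\to\Delta$, and the integrals of $\zeta_x$ over the outer arcs tend to harmonic measure. Thus $d^\beta(f)\to d(f)$, and \eqref{warm} converges to the asserted formula for almost all $(a,t)$.

Finally let $\epsilon_r\to0$. Areas and conductances are continuous in $\sigma$, and minimizers are almost everywhere locally constant, so the identity persists.
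\end{proof}

\subsection{The Brownian limit and spanning trees}

Take independent exponential entries with mean one, subtract their average over $i$ for each $r$, and multiply by $\sqrt{n/m}$. Integrating out the averages and using \eqref{onebead}, we find that the conditional density on $\mathcal M_b$ is proportional to
\begin{equation}\label{density}
e^{-S},\qquad S=-\sqrt{mn}\,\min_j\sigma(1,j).
\end{equation}
This depends only on $a$. So in Proposition \ref{aa} we may take $t$ uniform and independent of $(a,b)$.

As $m\to\infty$ the partial sums of the rows converge to the $W_i$, and we may assume that the convergence is almost sure. For $0<k<n$, simultaneous jumps of a height function can be performed one at a time. Hence the discrete minima $\sigma_m(x)$ converge to $\sigma(x)$. It follows that $\sigma(k,\cdot)$ is convex. By Lemma \ref{rough}(i), Borel--Cantelli and monotonicity, almost surely
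\begin{equation}\label{largej}
\epsilon g_k(\epsilon)\to\gamma_kn\quad(\epsilon\to0),\qquad
\sigma(k,j)\sim-2\sqrt{\gamma_knj}\quad(j\to\infty).
\end{equation}
So $\sigma(k,\cdot)$ is strictly decreasing. Each cell $C_x$, $x\in V$, therefore stays away from the line $\nu=0$, and it is determined by a bounded number of values of $\sigma_m$. Thus cells, areas and conductances converge.

The occupied set of a minimizer is almost surely unique, \cite[Lemma 2.6]{KP}. It determines $h_x$, because a simultaneous jump at all levels would give $\sigma(k,j)=\sigma(k,j-1)$. A fixed time is almost surely not a jump time, so the heights $h_x(f)$ converge too.

\begin{proof}[Proof of Proposition \ref{tree}]
We first prove the estimate for finite $m$, assuming only $|c_e\nabla_eG|\le2$. We have $h(f)=d(f)+u-u'$, where $u=t-[t]$ and $u'=t+d(f)-[t+d(f)]$. Each of $u$ and $u'$ is uniform in the Voronoi cell of $\Z^{V_m}$. Also $\cE(G,d(f))=0$. By the Cauchy--Schwarz inequality it is enough to bound $\E\exp(s\cE(G,u))$ for $|s|\le2$.

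Taking gradients identifies $\Z^{V_m}$ with the lattice of integer cycles of $\Gamma$. Root $\Gamma$ at a vertex of $C_o$. We use the decomposition of the Voronoi cell of this lattice into parallelepipeds, \cite{ABKS}, \cite[section 7]{JS}, which can be stated as follows. Choose a spanning tree $T$ of $\Gamma$ with probability proportional to $\prod_{e^*\in T}c_e^{-1}$. Let $\chi_e=1/2$ on the edges of $T$, oriented away from the root, and let the other $\chi_e$ be independent and uniform in $[-1/2,1/2]$. Then the orthogonal projection of $\chi$ onto the cycles, for the inner product $\sum c_e\chi_e\chi'_e$, is uniform in the Voronoi cell.

So $\cE(G,u)$ is distributed as $\sum_ec_e\chi_e\nabla_eG$. Given $T$, the uniform variables contribute a factor at most $\exp(s^2\sum_e(c_e\nabla_eG)^2)$. The rest of the sum is $Y=\sum_p\xi(p,p')$, where $p'$ is the parent of the vertex $p$, and $\xi=\pm\frac12c_e\nabla_eG$ is antisymmetric. We have $\E Y=0$, since the Voronoi cell is symmetric. On functions vanishing at the root, define
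\[
\mathcal L_s\phi(p)=\sum_{e^*=pp'}c_e^{-1}e^{s\xi(p,p')}(\phi(p)-\phi(p')),\qquad
K=\mathcal L_0^{-1/2}(\mathcal L_s-\mathcal L_0)\mathcal L_0^{-1/2}.
\]
The directed matrix-tree theorem and Carleman's inequality give
\[
\E e^{sY}=\det(I+K)\le\exp\bigl(\operatorname{tr}K+\tfrac12\|K\|_{HS}^2\bigr).
\]
Differentiating the matrix-tree formula shows that
\[
\operatorname{tr}K=\E\sum_p(e^{s\xi(p,p')}-1)\le Cs^2\sum_e(c_e\nabla_eG)^2 .
\]
Let $(\phi_l)$ be an orthonormal basis for the form $\langle\phi,\mathcal L_0\phi\rangle$. By Bessel's inequality in $l'$,
\[
\|K\|_{HS}^2=\sum_{l,l'}\langle\phi_l,(\mathcal L_s-\mathcal L_0)\phi_{l'}\rangle^2
\le Cs^2\sum_{e^*=pp'}c_e(\nabla_eG)^2\sum_l\bigl(\phi_l(p)^2+\phi_l(p')^2\bigr).
\]
Since $\sum_l\phi_l(p)^2$ is the resistance between $p$ and the root, the estimate follows.

Every finite part of the limiting $\Gamma$ is a limit of parts of the discrete networks. So $\limsup\cS_m(G)\le\cS(G)$ for fixed $G$. Multiply $\exp(s\cE(G,h(f))-Cs^2\cS_m(G))$ by a bounded continuous non-negative function of finitely many values of $\sigma_m$, and apply Fatou's lemma. This gives the conditional estimate for fixed $G$ on the event $\max_e|c_e\nabla_eG|<2$. It holds simultaneously for all rational $G$, and then by continuity for $G$ depending on $\sigma$.
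\end{proof}

\subsection{Derivation of the exponential law}

By \eqref{density}, $\alpha(x)=\partial S/\partial a_x$ is almost everywhere a positive multiple of the Green function of $V_m$ with pole at the point $(1,j^*)$ that minimizes $\sigma(1,\cdot)$. We show that $\alpha$ is asymptotically proportional to $j$.

\begin{lemma}\label{linear}
Given $x,y\in V$ and $K,J_0,\delta'>0$, there is a $J_1$ such that the following holds for all large $m$. If
\begin{equation}\label{twosided}
K^{-1}\sqrt j\le-\sigma_m(k,j)\le K\sqrt j\qquad(0<k<n,\ J_0\le j\le J_1),
\end{equation}
then $\alpha(y)/j_y\le(1+\delta')\,\alpha(x)/j_x$.
\end{lemma}

\begin{proof}
Constants may depend on $K$. By \eqref{twosided} and convexity, $j^*\gtrsim J_1$. Let $CJ_0\le J\le J_1/C$ and $\epsilon=J^{-1/2}$. Apart from the cells of $(0,0)$ and $(n,0)$, the cells meeting the line $\nu=-\epsilon$ have $j\asymp J$. For almost every $\epsilon$ they form a path $\Pi_\epsilon$ with fewer than $n$ vertices. Let $U_\epsilon$ be the set of points of $V_m$ whose cells meet $\{\nu\le-\epsilon\}$.

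Let $u$ be harmonic for $j\le CJ$, positive on $U_{\epsilon/C'}$ and zero on $\partial$. We claim that $\rho=u/j$ satisfies
\begin{equation}\label{harnack}
\max_{U_\epsilon}\rho\lesssim\min_{U_\epsilon}\rho .
\end{equation}
We use Moser's logarithmic estimate. The function $\rho$ is harmonic for the conductances $c'_{xy}=c_{xy}j_xj_y$. Take a smooth cutoff $\eta$, supported in $1/2\le k\le n-1/2$, $j\asymp J$, which equals $1$ on $\Pi_{\epsilon'}$ for $\epsilon/2\le\epsilon'\le\epsilon$. Testing the equation against $\eta^2/\rho$, and using \eqref{cacc} and \eqref{cutoff}, we get
\[
\sum_{e:\ \eta=1\text{ at both ends}}c'_e(\nabla_e\log\rho)^2\le\sum_ec'_e(\nabla_e\eta)^2=\cE(\eta j)\lesssim J^{3/2}.
\]
The side $e^*$ has extent at most $nc_e$ in the $\nu$ direction. So the left side is at least
\[
cJ^2\int_{\epsilon/2}^\epsilon\sum_{e\in\Pi_{\epsilon'}}(\nabla_e\log\rho)^2\,d\epsilon'.
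\]
Hence $\log\rho$ has bounded oscillation on some $\Pi_{\epsilon'}$. This path separates the cells below the line from those above it, and \eqref{harnack} follows from the maximum principle.

Apply \eqref{harnack} to $\alpha$ at the largest admissible $J$. Then apply it to $\alpha-\rho_-j$ and $\rho_+j-\alpha$, where $\rho_\pm$ are bounds for $\alpha/j$ on $U_{\epsilon/C'}$. The oscillation of $\alpha/j$ on $U_\epsilon$ is at most a fixed fraction of its oscillation on $U_{\epsilon/C'}$. The number of available scales tends to infinity with $J_1$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{areas}]
We first check that \eqref{twosided} is stable under changes of the areas. Follow a uniformly chosen horizontal line from $C_x$ to the left. This defines a unit flow from $x$ to the boundary, with energy at most $n$ divided by the height of $C_x$. Vertical lines give energy at most $j_x$ divided by the width. So the Green function with pole $x$ is at most $(nj_x/a_x)^{1/2}$, which is integrable at $a_x=0$. Hence a bounded change of two given areas changes $\sigma_m$ by a bounded amount, uniformly in $m$. Such a change preserves \eqref{twosided}, with larger $K$ and $J_0$.

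Put $\xi_x=j_xa_x$, and fix $x\ne y$ and $s,\delta'>0$. By \eqref{largej}, we can choose $K$ and $J_0$ so that, for every $J_1$, \eqref{twosided} holds with probability close to one when $m$ is large. On this event, Lemma \ref{linear} shows that the density $e^{-S}$ does not decrease when we lower $\xi_x$ by $(1+\delta')s$ and raise $\xi_y$ by $s$. Let $m\to\infty$ and then $\delta'\to0$. For bounded continuous $\phi\ge0$ depending on finitely many coordinates, and all but countably many $s$, we obtain
\[
\E[\phi(\xi);\,\xi_x>s]\le\E[\phi(\xi+s\delta_x-s\delta_y);\,\xi_y>s].
\]
Exchanging $x$ and $y$ gives equality. So $\xi_x$ is uniform in $[0,\xi_x+\xi_y]$, given $\xi_x+\xi_y$ and the other coordinates. Every finite family of the $\xi_x$ is therefore uniform on a simplex, given its sum. By de Finetti's theorem for such laws, \cite{DF}, there is a random $M\ge0$ given which the $\xi_x$ are independent exponentials with mean $M$.

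It remains to find $M$. Put $g_0=g_n=\gamma_0=\gamma_n=0$, let a hat denote the concave envelope in $k$, and let $D_k^2$ be the second difference. The cells with first coordinate $k$ meet the line $\nu=-\epsilon$ in a set of length $-D_k^2\hat g_k(\epsilon)$. By \eqref{largej}, their area between $\nu=-1$ and $\nu=-\epsilon$ is $(-nD_k^2\hat\gamma_k+o(1))\log(1/\epsilon)$. The cells on the line have $j\asymp\epsilon^{-2}$, so this area is also $(2M+o(1))\log(1/\epsilon)$. Hence $\hat\gamma_k=(M/n)k(n-k)$. This is non-zero and thus strictly concave, so $\gamma=\hat\gamma$. Finally $\gamma_1=n-1$ gives $M=n$.
\end{proof}

\section{Asymptotics of the phase diagram}

\subsection{Resistances and the Green function}

By symmetry we describe only the half $k\le n/2$ of the strip. A {\it box} is a rectangle $Q=[\kappa/2,\kappa]\times[J/2,J]$, where $\kappa\ge1$ is one of $n/2,n/4,\dots$, and $J\le n^{46}$ is a power of two. There are $O(L^2)$ boxes. We write $Q^*$ for a fixed slight dilation of $Q$ about its centre. Put
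\[
\mu=\min(\kappa,J),\qquad\Lambda=\frac{n\sqrt{\kappa J}}{\mu^2},\qquad
A=\operatorname{diag}(\mu/\kappa,\mu/J),\qquad q=\det A .
\]
Then $AQ$ is a square of side $\mu/2$, and $\Lambda q=n/\sqrt{\kappa J}$. By \eqref{crude}, the function $\tilde\sigma=\Lambda^{-1}\sigma\circ A^{-1}$ is $O(\mu^2)$ near $AQ^*$. Call a box {\it steep} if $L^4\le\kappa<J$. The information we need on $\sigma$ is collected in the next lemma, whose proof is postponed to section 4.2.

\begin{lemma}\label{regular}
There are numbers $1\le s_Q\lesssim L$, whose sum over the boxes that are not steep is $O(L^2)$, such that the following hold with high probability. Here $\nabla$ denotes any subgradient.
\begin{itemize}
\item[(a)] $|\nabla\tilde\sigma(p)-\nabla\tilde\sigma(p')|\lesssim|p-p'|+s_Q$ for $p,p'\in AQ^*$.
\item[(b)] If $p$ is within distance $\delta n/2$ of a class as in Theorem \ref{main}, and $r=|\nabla\sigma(p)-\nabla\sigma(p')|\le cn$, then $|p-p'|\lesssim r+L$.
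\item[(c)] If $L^4/10\le k\le cn$ and $k/10\le j\le n^{47}$, then
\[
\sigma(k,j)=-2n\sqrt{kj}\,\bigl(1+O(k/n+\sqrt{L/k})\bigr).
\]
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{green}]
Consider an edge with an endpoint in $Q$. Call it {\it short} if it is parallel to the axis that $A$ contracts; if $\kappa=J$, no edge is short. A short edge has $|e|=1$ and $|Ae|=q$. All other edges have $|Ae|\ge1$. The gradient of $\tilde\sigma$ jumps by $c_e|Ae|/(\Lambda q)$ across $Ae$. So (a) gives
\begin{equation}\label{ce}
c_e\lesssim\Lambda s_Q\ \text{ for short edges},\qquad c_e\lesssim\Lambda qL\ \text{ otherwise}.
\end{equation}

{\it Step 1: the dual network.} We show that, if $e$ has an endpoint $x\in Q\cap U$,
\begin{equation}\label{Re}
R_e\lesssim\Lambda qL .
\end{equation}
Vertices of $\Gamma$ correspond to faces of the network in the strip, so a generic segment in the strip gives a path in $\Gamma$. A random segment gives a unit flow with energy at most $\sum_{e'}c_{e'}P_{e'}^2$, where $P_{e'}$ is the probability of crossing $e'$. We work in the coordinates given by $A$. The Euclidean Laplacian of $\tilde\sigma$ is a measure $\mathfrak m$ with density $c_{e'}|Ae'|/(\Lambda q)$ on each $Ae'$. By (a), it gives mass $O(r(r+L))$ to discs of radius $r$.

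Take a point $p$ very close to $Ax$, in any given face at $x$. Join $p$ to a uniform point in a disc of radius $c\mu$ inside $AQ^*$. Choose this disc on the same side as $p$ of the line through $Ax$ in the short direction. Then $P_{e'}$ is at most a constant times the angle which the part of $Ae'$ in the swept region subtends at $p$. Consequently
\[
P_{e'}^2\lesssim|Ae'|\int_{Ae'\cap AQ^*}\frac{|dp'|}{1+|p'-p|^2}.
\]
This is the Cauchy--Schwarz inequality if $Ae'$ has distance at least $1/2$ from $p$. A closer edge which can be crossed is not short, and then the right side is bounded below. So the energy is at most
\[
C\Lambda q\int_{AQ^*}\frac{\mathfrak m(dp')}{1+|p'-p|^2}\lesssim\Lambda qL .
\]
A segment between uniform points in two such discs, in the same box or in adjacent boxes, crosses a line element $|dp'|$ with probability $O(|dp'|/\mu)$. Since $\mathfrak m$ has mass $O(\mu^2)$ there, its flow has energy $O(\Lambda q)$. We can reach the box of $o$ by increasing $\kappa$ and $J$, and $\Lambda q$ decreases geometrically along the way. The triangle inequality for resistances now gives \eqref{Re}.

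{\it Step 2: the size of $G$.} Fix $B_0\in C_{x_0}$; then $|B_0|\lesssim n$. By (b), the disc of radius $cn$ about $B_0$ lies in $\{\nu<0\}$, and by (a), $C_{x_0}$ has diameter $O(L)$. So $x_0\in U$. The Euclidean Laplacian $\mathfrak m'$ of $F$ has density $|e|$ on $e^*$. By (b), it gives mass $O(r(r+L))$ to the disc of radius $r\le cn$ about $B_0$. By \eqref{crude}, $F=O(n^2)$ on any region $\{|B|\lesssim n,\ -\nu\gtrsim n\}$, so $\mathfrak m'$ has mass $O(n^2)$ there. Also by \eqref{crude}, the quadrant $\lambda,\nu\le-Cn$ lies in $C_{(0,0)}$.

Let $G(y)>0$. The set $\{G\ge G(y)\}$ is connected and contains $x_0$. Suppose that the union of its cells contains a curve from $B_0$ to the circle of radius $r\le cn/2$ about $B_0$. Choose a line with uniform direction between $(-2,-1)$ and $(-1,-2)$, and with uniform signed distance in $[-r,r]$ from $B_0$. It meets the curve with probability bounded below. Condition on this, and follow the line from the curve until it leaves the cells of $U$.

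This gives a unit flow from $\{G\ge G(y)\}$ to the complement of $U$. The flow through $e$ is $O(\int_{e^*}|dB|/(r+|B-B_0|))$. Since $\cE(\min(G,G(y)))\le G(y)$, the value $G(y)$ is at most the energy of any such flow. By the Cauchy--Schwarz inequality,
\[
G(y)\lesssim\int\frac{\mathfrak m'(dB)}{(r+|B-B_0|)^2}\lesssim1+\log\frac nr+\frac Lr ,
\]
where the integral is over the region swept by the rays. For $y=x_0$ we can take $r\asymp a_{x_0}^{1/2}$, so
\begin{equation}\label{pole}
\cE(G)=G(x_0)\lesssim L(1+a_{x_0}^{-1/2}).
\end{equation}
If $|y-x_0|\ge\delta n/10$, then (b) allows $r\asymp n$, so $G(y)\lesssim1$. Also by (b), edges with an endpoint within $\delta n/2$ of $x_0$ have length $O(L)$. Comparison with the harmonic functions $k$, $n-k$ and $j$ now gives
\begin{equation}\label{barrier}
G(k,j)\lesssim\min(k,n-k,j)/n\qquad\text{if }|(k,j)-x_0|\ge\delta n/10 .
\end{equation}
This includes the second assertion of the proposition.

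{\it Step 3: summation.} Assign each edge with $\nabla_eG\ne0$ to a box containing the endpoint where $G$ is larger. There are $O(1)$ boxes for which $Q^*$ comes within $\delta n/5$ of $x_0$, and they have $\Lambda\asymp1$. By \eqref{ce}, \eqref{Re} and \eqref{pole}, they contribute $O(L^2(1+a_{x_0}^{-1/2}))$ to $\cS(G)$.

For any other box take a smooth cutoff $0\le\eta\le1$, equal to $1$ on $Q$ and supported in $Q^*$. Let $u=k$ if $\kappa\le J$, and $u=j$ otherwise. An edge assigned to $Q$ has $|\nabla_eG|\le|\nabla_e(\eta G)|$. By \eqref{cacc}, \eqref{barrier} and \eqref{cutoff},
\[
\sum_{e\text{ assigned to }Q}c_e(\nabla_eG)^2\le\cE(\eta G)\lesssim n^{-2}\cE(\eta u)\lesssim\frac1\Lambda .
\]
So $Q$ contributes $O(qL+s_Q)$ to $\cS(G)$. The term $s_Q$ accounts only for $\sum c_e^2(\nabla_eG)^2$ over the short edges. Now $\sum_Qq\lesssim L$, and for a small constant $c_1$ there are $O(L)$ boxes with $\kappa\ge c_1n$. It remains to bound the contribution of the short edges in steep boxes with $\kappa<c_1n$. The ratio $J/\kappa$ takes $O(L)$ values and $s_Q\lesssim L$. Hence it is enough to show that
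\begin{equation}\label{sector}
\sum_Q\Lambda\sum_{e\text{ short}}c_e(\nabla_eG)^2\lesssim1,
\end{equation}
where $Q$ runs over these boxes with a fixed value of $J/\kappa$.

{\it Step 4: proof of \eqref{sector}.} Let $\phi$ be a smooth cutoff in $j/k$ at scale $J/\kappa$, multiplied by a cutoff in $k$ which varies only in the first and last dyadic ranges of $k$ concerned. Choose it equal to $1$ on all the edges in \eqref{sector}. Put $\rho=nG/k$, with $\rho(0,0)=0$. By \eqref{barrier}, $\rho\lesssim1$ on the support of $\phi$ and at its neighbours. At every $x\in V\setminus\{x_0\}$ we have $\Delta k=0$ and $G\Delta G=0$, and therefore
\[
-\Delta(k\rho^2)(x)=\sum_yc_{xy}k_y(\rho(y)-\rho(x))^2 .
\]
Multiply by $\phi(x)^2$ and sum by parts. Let $k_e$ be the smaller value of $k$ at the ends of $e$, so that $|\nabla_e(k\rho^2)|\lesssim k_e|\nabla_e\rho|+|\nabla_ek|$. Absorbing the term with $\nabla_e\rho$ in the left side, we get
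\begin{equation}\label{weighted}
\sum_{e=xy}c_ek_e(\phi(x)^2+\phi(y)^2)(\nabla_e\rho)^2\lesssim
\sum_ec_e\bigl(k_e(\nabla_e\phi)^2+|\nabla_e\phi||\nabla_ek|\bigr).
\end{equation}

The right side is at most $\sum_ec_e|e|\int_e(k(\partial_e\phi)^2+|\partial_e\phi||\partial_ek|)$. Split the integrals into the ranges $k\asymp\kappa$, and put $\Sigma=n\sqrt{\kappa J}$. Let $\epsilon_\kappa=\kappa/n+\sqrt{L/\kappa}$, except in the first and last ranges, where we let $\epsilon_\kappa=1$. Outside these two ranges $\nabla^\perp\phi$ is an $O(1/(\kappa J))$ multiple of the radial vector $(k,j)$. The radial second derivative of $\sqrt{kj}$ vanishes. So (c) and integration by parts give, in every range,
\[
\int D^2\sigma(\nabla^\perp\phi,\nabla^\perp\phi)\lesssim\frac{\epsilon_\kappa\Sigma}{\kappa J},\qquad
\int\partial_j^2\sigma\lesssim\frac{\Sigma\kappa}J .
\]
By \eqref{hess} and the Cauchy--Schwarz inequality, the range contributes $O(\sqrt{\epsilon_\kappa}\,\Sigma/J)$. Here $\Sigma/J=n\sqrt{\kappa/J}$ is the same for all ranges, and $\sum_\kappa\sqrt{\epsilon_\kappa}\lesssim1$. Thus \eqref{weighted} is $O(n\sqrt{\kappa/J})$. On a short edge $k$ is constant, so
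\[
\Lambda(\nabla_eG)^2\lesssim n^{-1}\sqrt{J/\kappa}\;k_e(\nabla_e\rho)^2 .
\]
This proves \eqref{sector} and the proposition.
\end{proof}

\subsection{A local law for the cells}

Theorem \ref{areas} says that $\sigma$ solves a Monge--Amp\`ere equation with independent point masses. In two dimensions a partial Legendre transform turns such an equation into a linear one, and we use this classical device.

\begin{proof}[Proof of Lemma \ref{regular}]
{\it Step 1: the linear equation.} Define
\[
\Phi(\lambda,j)=\max_{0\le k\le n}(\lambda k-\sigma(k,j))=\inf_{\nu<0}(F(\lambda,\nu)-\nu j),
\]
where $k$ is real. This function is convex in $\lambda$, concave in $j$, and linear in $j$ between integers. We have $\Phi(\lambda,0)=\sum_i(\lambda-b_i)_+$. A point $(\lambda,\nu)$ is a subgradient of $\sigma$ at $(k,j)$ exactly when $k\in\partial_\lambda\Phi(\lambda,j)$ and $-\nu\in\partial_j\Phi(\lambda,j)$. For integers $j$ consider the measures
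\[
N_j=\partial_\lambda^2\Phi(\cdot,j),\qquad M_j=-\frac jnD_j^2\Phi(\lambda,j)\,d\lambda ,
\]
where $D_j^2$ is the second difference.

The measure $N_j$ has mass $n$. The quantity $-D_j^2\Phi(\lambda,j)$ is the length of the vertical chord at $\lambda$ through the cells of row $j$. So $M_j$ gives mass $ja_{(k,j)}/n$ to the projection of $C_{(k,j)}$ on the $\lambda$ axis, and $\partial_\lambda\Phi=k$ on this projection. For any interval $I$, the mass $M_j(I)$ therefore lies between two sums of $N_j(I)+O(1)$ consecutive independent exponentials with mean one. By Bernstein's inequality, with high probability, for all $I$ and $j\ge1$,
\begin{equation}\label{count}
|M_j(I)-N_j(I)|\lesssim L_j+\sqrt{LN_j(I)}.
\end{equation}
Here $L_j=L$ for $j\le n^{100}$, and $L_j=n\log j$ for larger $j$. We fix an environment satisfying \eqref{count}, \eqref{crude} and $\max|b_i|\lesssim\sqrt{nL}$. The rest of the proof is deterministic.

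Let $p_u(\lambda')=(4\pi u)^{-1/2}e^{-(\lambda'-\lambda)^2/4u}$. The $N_j$-mass between $\lambda$ and $\lambda'$ is at most $N_j(p_u)/p_u(\lambda')$. Integrating by parts and using \eqref{count}, we get, for derivatives of order $r=0,1,2$,
\begin{equation}\label{noise}
|(M_j-N_j)(p_u^{(r)})|\lesssim u^{-r/2}\Bigl(L_ju^{-1/2}+u^{-1/4}\sqrt{LN_j(p_u)}\Bigr).
\end{equation}
The function $\Phi_u(\lambda,j)=\int\Phi(\lambda',j)p_u(\lambda')\,d\lambda'$ satisfies
\[
\Bigl(\partial_u+\frac jnD_j^2\Bigr)\Phi_u=(N_j-M_j)(p_u).
\]

Let $Z_s$ be the birth and death process started at $j$ which jumps by $+1$ and by $-1$ at rate $Z_s/n$ each, and let $\tau$ be its extinction time. From now on $\E$ and $\PP$ refer to this process. The variable $Z_s$ has mean $j$, and it is a sum of $\operatorname{Bin}(j,n/(n+s))$ independent positive geometric variables. In particular, with $y=\sqrt{nj}$,
\[
\PP[\tau\le s]=(1+n/s)^{-j},\qquad\PP[\tau>s]\asymp\min(1,y^2/s).
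\]
For $j\le n^{50}$ we also have $\E L_{Z_s}^4\lesssim L^4$. Dynkin's formula gives
\begin{equation}\label{dynkin}
\Phi_u(\lambda,j)=\E\,\Phi_{u+\tau}(\lambda,0)+\int_0^\infty\E\bigl[(M_{Z_s}-N_{Z_s})(p_{u+s});\,\tau>s\bigr]\,ds .
\end{equation}
There is no term from $s=\infty$, since $0\le\Phi(\lambda,j)\lesssim n|\lambda|+n^{3/2}\sqrt{j+1}$.

{\it Step 2: the density.} Assume $2\max|b_i|\le y$, $j\le n^{50}$ and $|\lambda|\le n^{50}$. Put $z=|\lambda|+y$ and $\varrho=ny^2/z^3$. Let $\ell$ satisfy
\begin{equation}\label{ell}
\ell\le z/L,\qquad\ell\varrho\ge C_0L\vartheta,\quad\text{where }\vartheta=\min(1,y/\ell)
\end{equation}
and $C_0$ is a large constant. Note that $\vartheta\ge y/z$. We claim that
\begin{equation}\label{local}
\partial_\lambda^2\Phi_{\ell^2}(\lambda,j)=N_j(p_{\ell^2})\asymp\varrho .
\end{equation}

Put $m(s)=\E N_{Z_{s\wedge\tau}}(p_{\ell^2+s\wedge\tau})$. Then $m(\infty)=\sum_i\E p_{\ell^2+\tau}(b_i)\asymp\varrho$. Indeed, the lower bound comes from the event $\tau\asymp z^2$. For $|\lambda|\le2y$ the upper bound follows from $\E\tau^{-1/2}\lesssim1/y$. For $|\lambda|>2y$ use $p_{\ell^2+\tau}\lesssim p_{2\ell^2}+p_{2\tau}$. The first term is negligible because $\ell\le z/L$, and $\tau$ has density at most $y^2/s^2$.

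Let $m^*=\sup m$. Dynkin's formula for the second derivative, \eqref{noise} and the Cauchy--Schwarz inequality give
\begin{align*}
\sup_s|m(s)-m(\infty)|&\lesssim\int_0^\infty\min\Bigl(1,\frac y{\sqrt s}\Bigr)
\Bigl(\frac L{(\ell^2+s)^{3/2}}+\frac{\sqrt{Lm^*}}{(\ell^2+s)^{5/4}}\Bigr)ds\\
&\lesssim\vartheta\bigl(L/\ell+\sqrt{Lm^*/\ell}\bigr)\le\varrho/C_0+\sqrt{\varrho m^*/C_0}.
\end{align*}
For large $C_0$ this implies $m^*\lesssim\varrho$ and \eqref{local}. Integrating the Gaussian tails against $N_j$, we also get
\begin{equation}\label{smooth}
|\Phi_{\ell^2}-\Phi|\lesssim\ell^2\varrho,\qquad|\partial_\lambda\Phi_{\ell^2}-\partial_\lambda\Phi|\lesssim\ell\varrho .
\end{equation}
Since $y^2/z^2=z\varrho/n$, condition \eqref{ell} is met by
\begin{equation}\label{choice}
\ell\asymp L/\varrho\ \text{ if }z\varrho\gtrsim L^4,\qquad\ell\asymp z/L^4\ \text{ if }1\lesssim z\varrho\lesssim L^4,
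\end{equation}
with a large enough constant in the first case.

{\it Step 3: the position of the cells.} By convexity $|\nabla\tilde\sigma|\lesssim\mu$ on $AQ^*$. For $J\le C_1L$ we can therefore take $s_Q=\mu$ in (a). These values have sum $O(L^2)$. Assume now that $J>C_1L$, where $C_1$ is so large that $2\max|b_i|\le y$ in all the rows considered.

Let $(\lambda,\nu)$ be a subgradient at $(k,j)\in Q^*$. By \eqref{crude} and convexity, $z\lesssim n\sqrt{J/\kappa}$, that is, $z\varrho\gtrsim\kappa$. Apply \eqref{local} and \eqref{smooth} on $[\lambda-z/2,\lambda]$, in the two rows next to $j$. They show that $\partial_\lambda\Phi$ increases by at least $cz\varrho$ on this interval, so $k\gtrsim z\varrho$. Hence
\[
z\asymp n\sqrt{J/\kappa},\qquad\varrho\asymp\kappa/z .
\]
The same argument gives $\partial_\lambda\Phi(0,j)\gtrsim n$. So $\lambda\asymp-z$ if $\kappa\le cn$.

{\it Step 4: the other derivatives.} Consider the rectangle with sides $cz$ and $cJ$ centred at $(\lambda,j)$. Choose one $\ell$ for it as in \eqref{choice}, using the first case if $\kappa\ge L^4$. Put $s_Q=1+\mu\ell/z$. Then $s_Q\asymp1+L\mu/\kappa$ if $\kappa\ge L^4$, and $s_Q\asymp1$ otherwise. These numbers have the properties stated in the lemma. We claim that, in the rectangle,
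\begin{equation}\label{others}
|D_j^2\Phi_{\ell^2}|\lesssim\kappa z/J^2,\qquad
|\partial_\lambda\Phi_{\ell^2}(\cdot,j+1)-\partial_\lambda\Phi_{\ell^2}(\cdot,j)|\lesssim\kappa/J .
\end{equation}
By \eqref{noise} and \eqref{ell}, $M_j(p_{\ell^2})\lesssim\varrho/\vartheta\lesssim\kappa/y$. Since $n/j=y^2/j^2$, this gives the first bound.

For the second we differentiate \eqref{dynkin} once. The likelihood ratio of $\operatorname{Bin}(j,n/(n+s))$ with respect to $\operatorname{Bin}(j+1,n/(n+s))$ has variance $n/((j+1)s)$. By the Cauchy--Schwarz inequality and \eqref{noise}, the integral terms for $j$ and $j+1$ differ by at most a constant times
\[
\int_0^\infty\sqrt{\frac n{Js}}\Bigl(\frac L{\ell^2+s}+\frac{\sqrt{L\varrho}}{(\ell^2+s)^{3/4}}\Bigr)ds
\lesssim\frac yJ\cdot\frac\varrho\vartheta\lesssim\frac\kappa J .
\]
The main term is $\E\psi(\tau)$, where $\psi(s)=\partial_\lambda\Phi_{\ell^2+s}(\lambda,0)\in[0,n]$. The time $\tau$ is the maximum of $j$ independent variables. Adding one more changes it with probability $1/(j+1)$, independently of the new maximum. So the main term changes by $O(n/J)$, which is enough if $\kappa\ge cn$. If $\kappa<cn$, then $\lambda<\min b_i$ and $\psi$ is increasing. The change is then at most $\E\psi(\tau)/(j+1)$, computed for $j+1$, and $\E\psi(\tau)\lesssim ny^2/z^2\asymp\kappa$. This proves \eqref{others}.

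{\it Step 5: proof of} (a) {\it and} (b). Let $\tilde\Phi$ be the partial Legendre transform of $\tilde\sigma$. It is obtained from $\Phi$ by measuring $\lambda$ in units of order $z/\mu$, measuring $j$ in units $J/\mu$, and dividing by $\Lambda\asymp\kappa z/\mu^2$. Let $\Psi$ be obtained in the same way from $\Phi_{\ell^2}$, mollified in $j$ over one row. By \eqref{local}, \eqref{smooth} and \eqref{others},
\[
|\tilde\Phi-\Psi|\lesssim s_Q^2,\qquad|D^2\Psi|\lesssim1,\qquad\partial_\lambda^2\Psi\gtrsim1
\]
on a square of side $c\mu$. In proving (a) we may assume that $s_Q$ and $|p-p'|$ are small compared with $\mu$. Since $\tilde\Phi$ is convex in one variable and concave in the other, its one-sided derivatives are within $O(s_Q)$ of those of $\Psi$. So in the rescaled variables the subgradient relation reads
\[
k=\partial_\lambda\Psi(\lambda,j)+O(s_Q),\qquad\nu=-\partial_j\Psi(\lambda,j)+O(s_Q).
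\]
Solve the first equation for $\lambda$. The solution stays in the square, by the monotonicity of $\partial_\lambda\tilde\Phi$. It is a Lipschitz function of $(k,j)$ up to $O(s_Q)$, and by the second equation so is $\nu$. This is (a).

In (b) we have $\kappa\asymp J\asymp n$ and $\vartheta=1$. For large $C_0$, \eqref{noise} then gives $M_j(p_{\ell^2})\asymp\varrho$, so $-\partial_j^2\Psi\gtrsim1$. Solving the second equation for $j$ in the same way proves (b).

{\it Step 6: proof of} (c). Use \eqref{dynkin} with $u=0$. Since $N_j(p_s)\lesssim ns^{-1/2}$, \eqref{noise} and H\"older's inequality bound the integral by
\[
C\sqrt{nL}\int_0^\infty s^{-1/2}\min(1,y^2/s)^{3/4}\,ds\lesssim n\sqrt{Lj}.
\]
For $\lambda\asymp-n\sqrt{j/k}$ the main term equals $\sum_i\int_0^\infty\PP[\tau>s]\,p_s(b_i)\,ds$. We have $\PP[\tau>s]=y^2/s+O(y^4/s^2)$ and $\int_0^\infty p_s(b_i)s^{-1}ds=1/|\lambda-b_i|$. Hence
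\[
\Phi(\lambda,j)=\frac{n^2j}{|\lambda|}\bigl(1+O(k/n+\sqrt{L/k})\bigr).
\]
By the argument of Step 3, the maximum in $\sigma(k,j)=\max_\lambda(\lambda k-\Phi(\lambda,j))$ is attained in this range of $\lambda$. So is the maximum of $\lambda k-n^2j/|\lambda|$ over $\lambda<0$, which equals $-2n\sqrt{kj}$. This proves (c).
\end{proof}

\end{document}
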